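\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\mathbb{S}^{\infty}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Weak indivisibility in Hilbert space and ultrametricity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05D10. Secondary: 46B03, 46C05, 03E02, 51F99}
\keywords{Ramsey theory, distortion, Hilbert sphere, ultrametric space}

\begin{document}

\begin{abstract}
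We determine the metric spaces $\m K$ such that, whenever the Hilbert sphere is colored blue and red, either $\m K$ embeds near the blue part or the whole sphere embeds near the red part. They are the separable ultrametric spaces of diameter at most $\sqrt2$. This proves the strong form of the Odell--Schlumprecht distortion theorem left open by Nguyen Van Th\'e and Sauer. We also construct a distortion of $\ell_2$ that is witnessed at the optimal rate in every finite dimensional subspace, and we solve the corresponding partition problems for $\ell_2$, for orthonormal $k$-tuples and for the countable Hilbert spheres.
\end{abstract}

\maketitle

\section{Introduction.}

This article is about partitions of the real Hilbert space $\ell_2$ and of its unit sphere $\s$. Like the Urysohn space $\m U$, these metric spaces are \emph{ultrahomogeneous}: isometries between their finite subsets extend to surjective self-isometries. Below, all embeddings are isometric, and $(Y)_\e$ is the set of points of the ambient space whose distance to $Y$ is at most $\e$. Two classical results govern the partitions of $\s$.

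\begin{thm*}[Milman \cite{Mi}]
Let $\s=B\cup R$ and $\e>0$. Every compact subset of $\s$ embeds in $(B)_\e$ or in $(R)_\e$.
\end{thm*}

\begin{thm*}[Odell--Schlumprecht \cite{OS}]
There are a partition $\s=B\cup R$ and $\e>0$ such that $\s$ embeds neither in $(B)_\e$ nor in $(R)_\e$.
\end{thm*}

Between these statements lies an unbalanced problem, in which one asks for a given configuration in blue or for the whole space in red.

\begin{defn}
A metric space $\m K$ is \emph{unavoidable} in a metric space $\m X$ when for every partition $X=B\cup R$ and every $\e>0$, either $\m K$ embeds in $(B)_\e$ or $\m X$ embeds in $(R)_\e$.
\end{defn}

Requiring this for all finite subspaces $\m K$ of $\m X$, with $\e=0$, gives the property known as \emph{weak indivisibility}. Nguyen Van Th\'e and Sauer proved in \cite{NS} that every compact metric space is unavoidable in $\m U$. For $\s$ they were led to ask whether the distortion theorem remains true with a great circle on the blue side. They report that Schlumprecht met an obstruction when trying to adapt the method of \cite{OS} to this end, and they keep the statement as a hypothesis \cite[Section 5.2]{NS}. We prove that statement, and in fact decide every instance of the problem. Recall that a metric $d$ is an \emph{ultrametric} when $d(a,c)\le\max\{d(a,b),d(b,c)\}$ for all $a,b,c$.

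\begin{thm}\label{thm:sphere}
A metric space is unavoidable in $\s$ iff it is separable, ultrametric and of diameter at most $\sqrt2$.
\end{thm}

Thus not only the circle, but every triangle with three different side lengths can be avoided, in sharp contrast with $\m U$. On the other hand, the positive half of the theorem needs no compactness. For Hilbert space itself we obtain:

\begin{thm}\label{thm:hilbert}
A metric space is unavoidable in $\ell_2$ iff it is separable, ultrametric and bounded.
\end{thm}

From now on, a \emph{subspace} of $\ell_2$ is a closed linear subspace, of infinite dimension unless we specify otherwise. A subset of $\s$ is \emph{asymptotic} when it meets every subspace. The negative halves of Theorems \ref{thm:sphere} and \ref{thm:hilbert} come from an asymptotic set that is almost ultrametric. The same set yields a renorming. Odell and Schlumprecht found equivalent norms that are large somewhere and small somewhere on the unit sphere of each subspace. We show that the small values can be forced into every finite dimensional subspace, at the best possible rate.

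\begin{thm}\label{thm:norm}
For every $0<\e<1$ there is a norm $N$ on $\ell_2$, with $\e\|\cdot\|\le N\le\|\cdot\|$, such that:
\begin{enumerate}
\item every infinite dimensional subspace contains some $x\in\s$ with $N(x)=1$,
\item for every $n\ge1$, every $n$-dimensional subspace contains some $x\in\s$ with $N(x)\le\sqrt{1/n+\e^2}$.
\end{enumerate}
Conversely, for any norm $N\le\|\cdot\|$ satisfying \textup{(i)} and any $n$, there is an $n$-dimensional subspace on which $N\ge\|\cdot\|/\sqrt n$.
\end{thm}

We next color tuples instead of points. A \emph{$k$-frame} is a linear isometry $u:\R^k\to\ell_2$, that is, an orthonormal $k$-tuple. The set of $k$-frames is written $\V_k$, so that $\V_1=\s$. The relative position of two frames is given by the $k\times k$ matrix $u^*v$. Matrices and linear maps defined on $\R^k$ carry the Hilbert--Schmidt norm. A subset of $\V_k$ is \emph{asymptotic} when every subspace contains the range of one of its members. A \emph{copy} of $T\subset\V_k$ is a set $\{Uu:u\in T\}$, where $U$ is an orthogonal operator of $\ell_2$.

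\begin{defn}
A \emph{chain} is a map $\Gamma$ from $[0,1]$ to the symmetric $k\times k$ matrices such that $\Gamma(0)=0$, $\Gamma(1)=I$, and $\Gamma(t)-\Gamma(s)$ is positive semidefinite with trace $k(t-s)$ whenever $s\le t$. An \emph{overlap} on a set $T$ is a symmetric map $q:T^2\to[0,1]$ such that
\[ q(a,a)=1,\qquad q(a,c)\ge\min\{q(a,b),q(b,c)\}\qquad(a,b,c\in T).\]
A set $T\subset\V_k$ is a \emph{$(\Gamma,\e)$-tree} when it carries an overlap $q$ such that
\[ \forall u,v\in T\quad \|u^*v-\Gamma(q(u,v))\|\le\e.\]
When $\e=0$, we call $T$ a \emph{$\Gamma$-tree}.
\end{defn}

For $k=1$ the only chain is $\Gamma(t)=t$, and the $\Gamma$-trees are the ultrametric subsets of $\s$ of diameter at most $\sqrt2$. For $k\ge2$ there is a continuum of chains. They index the asymptotic sets that are minimal as far as finite configurations are concerned:

\begin{thm}\label{thm:frames}
Let $k\ge1$.
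\begin{enumerate}
\item For every chain $\Gamma$ and every $\e>0$, there is an asymptotic $(\Gamma,\e)$-tree in $\V_k$.
\item For every asymptotic set $A\subset\V_k$ there is a chain $\Gamma$ such that, for every $\e>0$, the set $(A)_\e$ contains a copy of every compact $\Gamma$-tree.
\end{enumerate}
\end{thm}

The first consequence below settles every problem with finitely many forbidden finite configurations. The second extends the statement asked for in \cite{NS} to all dimensions.

\begin{cor}\label{cor:forbid}
Let $T_1,\dots,T_n$ be finite subsets of $\V_k$. There are an asymptotic set $A\subset \V_k$ and $\e>0$ such that $(A)_\e$ contains no copy of any $T_i$ iff there is a chain $\Gamma$ for which no $T_i$ is a $\Gamma$-tree. When $k\ge2$, a single finite set $T$ can be avoided in this way iff two distinct members of $T$ have non-orthogonal ranges.
\end{cor}

\begin{cor}\label{cor:dim}
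For every $k\ge1$ there is $B\subset\s$ such that every subspace contains a $k$-dimensional subspace whose unit sphere lies in $B$, while $(B)_{1/100}$ contains the unit sphere of no $(k+1)$-dimensional subspace.
\end{cor}

Finally, let $S$ be a countable dense subset of $[0,2]$. Let $\s_S$ be the countable ultrahomogeneous metric space whose finite metric subspaces are, up to isometry, the finite linearly independent subsets of $\s$ with distances in $S$. Its completion is $\s$, see \cite{NVT} and \cite[Section 5]{NS}. It is shown in \cite{NS} that $\s_S$ is \emph{age-indivisible}: for any partition into two parts, each finite metric subspace embeds in one of the parts. The failure of weak indivisibility is obtained there under the hypothesis mentioned above, and so follows from Theorem \ref{thm:sphere}. The exact problem also has a complete answer, which differs from the approximate one.

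\begin{thm}\label{thm:countable}
Let $\m Y$ be a metric subspace of $\s_S$. The following are equivalent:
\begin{enumerate}
\item for every partition $\s_S=B\cup R$, either $\m Y$ embeds in $B$ or $\s_S$ embeds in $R$,
\item any two distinct points of $\m Y$ are at distance $\sqrt2$.
\end{enumerate}
\end{thm}

Age-indivisibility was separated from weak indivisibility, for structures built on vector spaces, in \cite{LNPS}, and Sauer returned to this comparison in \cite{Sa}. We have not been able to consult the latter article, and we claim no priority for the mere fact that $\s_S$ is not weakly indivisible.

Several of our tools are borrowed. We use the nearly orthogonal asymptotic sets of \cite{OS} as a black box, so we give no new proof of the distortion theorem. We combine them by the coding of Maurey--Rosenthal \cite{MR} and Gowers--Maurey \cite{GM}. This coding has already been applied to those sets to renorm $\ell_2$ without good unconditional sequences, see \cite{GM,OS,CKKM}. The point here is that it produces an ultrametric geometry, and that this geometry cannot be reduced further. The positive results use a stabilization argument in the tradition of \cite{MMT} and of Gowers' block Ramsey theorem \cite{G}. That separable ultrametric spaces embed in $\ell_2$ at all is due to Timan and Vestfrid \cite{TV}. Theorem \ref{thm:norm} uses a form of the zigzag lemma of \cite{CFPTT}. The word overlap comes from the theory of spin glasses, where ultrametric arrays and monotone paths of matrices also occur together \cite{P}; no result of that theory is needed.

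We proceed as follows. Section \ref{sec:coding} contains the construction for Theorem \ref{thm:frames}(i). Theorems \ref{thm:sphere}, \ref{thm:hilbert} and \ref{thm:norm} are proved in Sections \ref{sec:sphere}, \ref{sec:hilbert} and \ref{sec:norm}. Section \ref{sec:frames} completes the proof of Theorem \ref{thm:frames} and derives the corollaries. Section \ref{sec:countable}, which is elementary and independent of the others, deals with Theorem \ref{thm:countable}.

\section{Proof of Theorem \ref{thm:frames}(i)}\label{sec:coding}

We need the distortion theorem in the following form (see also the account in \cite{Ma}).

\begin{thm}[Odell--Schlumprecht \cite{OS}]\label{thm:OS}
For every $\delta>0$ there are asymptotic sets $C_n\subset\s$, $n\in\N$, such that $|\ip xy|\le\delta$ whenever $x\in C_n$, $y\in C_{n'}$ and $n\ne n'$.
\end{thm}

Some authors only require an asymptotic set to come arbitrarily close to every subspace. Replacing each $C_n$ by a small neighborhood shows that this makes no difference to the statement.

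Fix $k$, $\Gamma$ and $\e$. Choose an integer $m$ and then $\delta>0$ such that
\[ k/m+2k^2m\delta\le\e,\]
and take the sets $C_n$ given by Theorem \ref{thm:OS}. For $1\le i\le m$, let $\Delta_i$ be the positive square root of $\Gamma(i/m)-\Gamma((i-1)/m)$. Then $\|\Delta_i\|^2=k/m$ and $\sum_i\Delta_i^2=I$. Let $D$ be a countable dense subset of $\s$. Let $\sigma$ be an injection into $\N$ of the set of finite sequences of elements of $D$, the empty sequence included.

Call a sequence $(x_j,d_j)_{1\le j\le km}$ \emph{special} when $(x_j)$ is orthonormal and, for every $j$,
\[ d_j\in D,\qquad \|x_j-d_j\|\le\delta,\qquad x_j\in C_{\sigma(d_1,\dots,d_{j-1})}.\]
Given such a sequence, let $w_i$ be the frame $(x_{k(i-1)+1},\dots,x_{ki})$, and set
\[ u=\sum_{i=1}^m w_i\Delta_i.\]
The $w_i$ have orthogonal ranges, so $u^*u=\sum_i\Delta_i^2=I$ and $u$ is a frame. Let $A$ be the set of all frames obtained in this way.

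The set $A$ is asymptotic. Indeed, given a subspace $Y$, we can successively pick $x_j$ in $C_{\sigma(d_1,\dots,d_{j-1})}\cap Y\cap\{x_1,\dots,x_{j-1}\}^\perp$ and then $d_j\in D$ close to $x_j$.

For each member of $A$, fix one special sequence producing it. Let $u,u'\in A$ come from $(x_j,d_j)$ and $(x'_j,d'_j)$. Let $\lambda\in\{0,\dots,m\}$ be largest such that $d_j=d_j'$ for all $j\le k\lambda$, and put $q(u,u')=\lambda/m$. This defines an overlap on $A$. Since $\sigma$ is injective and $\|x_j-x'_j\|\le2\delta$ when $d_j=d'_j$, we have
\begin{align*}
|\ip{x_j}{x'_{j'}}|&\le\delta &&\text{if } j\ne j' \text{ or } j=j'>k(\lambda+1),\\
|\ip{x_j}{x'_{j}}-1|&\le2\delta &&\text{if } j\le k\lambda.
\end{align*}
Put $M_{ii'}=w_i^*w'_{i'}-I$ if $i=i'\le\lambda$, and $M_{ii'}=w_i^*w'_{i'}$ otherwise. Then
\[ u^*u'-\Gamma(\lambda/m)=\sum_{i,i'=1}^m\Delta_iM_{ii'}\Delta_{i'}.\]
By the preceding estimates, the operator norm of $M_{ii'}$ is at most $2k\delta$, except possibly when $i=i'=\lambda+1$, in which case it is at most $1$. As $\|\Delta_i\|\,\|\Delta_{i'}\|=k/m$, we get
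\[ \|u^*u'-\Gamma(q(u,u'))\|\le \frac km\,(1+2k\delta m^2)\le\e.\]
So $A$ is a $(\Gamma,\e)$-tree. \qed

\medskip

Say that a metric space is \emph{$\eta$-ultrametric} when $d(a,c)\le\max\{d(a,b),d(b,c)\}+\eta$ for all of its points $a,b,c$. If a set $A$ is $\eta$-ultrametric, then $(A)_\e$ is $(\eta+4\e)$-ultrametric.

\begin{lemma}\label{lem:almost}
For every $\eta>0$ there is an asymptotic subset of $\s$ that is $\eta$-ultrametric and has diameter at most $\sqrt2+\eta$.
\end{lemma}

\begin{proof}
Apply the construction with $k=1$ and $\e=\eta^2/8$. On $A$, the distance $\|a-b\|$ differs from $\sqrt{2-2q(a,b)}$ by at most $\sqrt{2\e}=\eta/2$. The latter function satisfies the ultrametric inequality and is bounded by $\sqrt2$.
\end{proof}

\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

An embedding of $\s$ into itself preserves inner products, and therefore extends to a linear isometry. So the isometric copies of $\s$ in $\s$ are exactly the unit spheres of subspaces.

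\subsection{The conditions are necessary}

Assume that $\m K$ is unavoidable in $\s$, and let $\e>0$. Take $A$ from Lemma \ref{lem:almost} with $\eta=\e$, and put $B=(A)_{2\e}$ and $R=\s\smallsetminus B$. The set $(R)_\e$ is disjoint from the asymptotic set $A$, so it contains no copy of $\s$. Hence $\m K$ embeds in $(B)_\e\subset(A)_{3\e}$. It follows that $\m K$ is separable, $13\e$-ultrametric and of diameter at most $\sqrt2+7\e$. We conclude by letting $\e$ tend to $0$.

\subsection{The conditions are sufficient}\label{sub:suff}

We set up the argument for an arbitrary $k\ge1$, as it will serve again in Section \ref{sec:frames}. For a linear subspace $Y$ of $\ell_2$, let $Y^k$ be the space of linear maps from $\R^k$ to $Y$. Fix a nonempty set $B\subset\ell_2^k$ and write $\phi(x)=\dist(x,B)$. For a subspace $Y$, $x\in\ell_2^k$ and $r\ge0$, define
\[ g_Y(x,r)=\sup_{Y'}\ \inf\{\phi(x+y): y\in (Y')^k,\ \|y\|=r\},\]
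where $Y'$ ranges over the subspaces of finite codimension in $Y$. This measures how close to $B$ one can bring $x$ by adding a vector of length $r$ taken far out in $Y$. Clearly $g_Y(x,0)=\phi(x)$ and
\begin{equation}\label{eq:lip}
|g_Y(x,r)-g_Y(x',r')|\le\|x-x'\|+|r-r'|.
\end{equation}
Moreover, for subspaces $X$ and $Y$,
\begin{equation}\label{eq:mono}
g_Y\ge g_X\quad\text{whenever $X\cap Y$ has finite codimension in $Y$.}
\end{equation}
Indeed, if $X'$ has finite codimension in $X$, then $X'\cap Y$ has finite codimension in $Y$. We rely on four lemmas, proved in Subsections \ref{sub:stab} to \ref{sub:tree}.

\begin{lemma}\label{lem:stab}
There is a subspace $Z$ of infinite codimension in $\ell_2$ such that $g_Y=g_Z$ for every subspace $Y\subset Z$.
\end{lemma}

Fix such a $Z$ and write $g=g_Z$. The next lemma provides a subspace in which every sufficiently long vector can be cut just before its last portion of length $r$.

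\begin{lemma}\label{lem:split}
Let $Y\subset Z$ be a subspace, $x\in\ell_2^k$ and $r,\eta>0$. There is a subspace $W\subset Y$ such that for every $w\in W^k$ with $\|w\|\ge r$, some $y\in Y^k$ satisfies
\[ 0\le\|y\|^2-(\|w\|^2-r^2)\le\eta^2\quad\text{and}\quad g(x+y,r)\le\phi(x+w)+2\eta.\]
\end{lemma}

It implies that one can move towards $B$ by steps of any prescribed length, with an arbitrarily small loss.

\begin{lemma}\label{lem:step}
Let $Y\subset Z$ be a subspace, $x\in\ell_2^k$, $r_1,r_2\ge0$ and $\eta>0$. There is $y\in Y^k$ such that $\|y\|=r_1$ and
\[ g(x+y,r_2)\le g\Big(x,\sqrt{r_1^2+r_2^2}\Big)+\eta.\]
\end{lemma}

\begin{lemma}\label{lem:tree}
Assume $k=1$. Let $x\in\ell_2$ and $r,\eta>0$, and let $\m K$ be a separable ultrametric space of diameter at most $r\sqrt2$. There is an embedding $\psi$ of $\m K$ in $\ell_2$ such that
\[ \forall a\in K\quad \|\psi(a)\|=r\quad\text{and}\quad\phi(x+\psi(a))\le g(x,r)+\eta.\]
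\end{lemma}

Granting these lemmas, let $\m K$ be separable and ultrametric, of diameter at most $\sqrt2$. Let $\s=B\cup R$ and $\e>0$. If $\s$ does not embed in $R$, then $B$ is asymptotic, and so $g(0,1)=0$. Lemma \ref{lem:tree} with $x=0$, $r=1$ and $\eta=\e$ embeds $\m K$ in $(B)_\e$. This proves Theorem \ref{thm:sphere}. \qed

\subsection{Proof of Lemma \ref{lem:stab}}\label{sub:stab}

Let $(x_n,r_n)_{n\in\N}$ list a countable dense subset of $\ell_2^k\times[0,\infty)$, each element appearing infinitely often. Start from a subspace $Y_0$ of infinite codimension. Since $g_Y(x,r)\le\phi(x)+r$ for all $Y$, we can choose subspaces $Y_{n+1}\subset Y_n$ such that
\[ g_Y(x_n,r_n)\le g_{Y_{n+1}}(x_n,r_n)+2^{-n}\quad\text{for every subspace }Y\subset Y_n.\]
Let $Z$ be the closed span of an orthonormal sequence $(z_n)$ with $z_n\in Y_n$. Each $Z\cap Y_n$ has finite codimension in $Z$. If $Y\subset Z$ is a subspace, then so is $Y\cap Y_n$, and by \eqref{eq:mono} we have, at the point $(x_n,r_n)$,
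\[ g_Z\le g_Y\le g_{Y\cap Y_n}\le g_{Y_{n+1}}+2^{-n}\le g_Z+2^{-n}.\]
So $g_Y=g_Z$ on a dense set, and everywhere by \eqref{eq:lip}. \qed

\subsection{Proof of Lemma \ref{lem:split}}

Fix $0<\theta<1$ with $\theta r^2\le\eta^2$. Index the coordinates of $\ell_2$ by $l=0,1,2,\dots$, and let
\[ F=\{v\in\ell_2: v_{2l+1}=\sqrt{1-\theta}\,v_l\text{ for all }l\}.\]
This is a subspace. Its dimension is infinite because each of the infinitely many orbits of $l\mapsto2l+1$ supports a nonzero vector of $F$. An element $v$ of $F^k$ has coordinates $v_l\in\R^k$ obeying the same relations. Put $\tau_n(v)=\sum_{l\ge n}\|v_l\|^2$. Summing along the orbit starting at $n$ gives $\tau_n(v)\ge\|v_n\|^2/\theta$, whence
\begin{equation}\label{eq:tail}
\tau_{n+1}(v)\ge(1-\theta)\tau_n(v).
\end{equation}
Each $l<n$ is sent to an index $\ge n$ by at most $n$ iterations of $l\mapsto 2l+1$, whence
\begin{equation}\label{eq:head}
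\sum_{l<n}\|v_l\|^2\le n(1-\theta)^{-n}\tau_n(v).
\end{equation}

We construct subspaces $Y_0\supset Y_1\supset\cdots$ of finite codimension in $Y$, and an orthonormal sequence $(z_n)$ with $z_n\in Y_n$. Given $z_0,\dots,z_{n-1}$, consider the compact set
\[ Q_n=\{y\in\spn(z_0,\dots,z_{n-1})^k:\|y\|^2\le n(1-\theta)^{-n}r^2\}.\]
Apply the definition of $g_Y=g$, with error $\eta/3$, at each point of a finite $\eta/3$-net of $x+Q_n$, and intersect the resulting subspaces with the previously chosen ones. By \eqref{eq:lip}, we obtain $Y_n$ such that
\begin{equation}\label{eq:net}
\phi(x+y+y'')\ge g(x+y,r)-\eta\quad\text{whenever } y\in Q_n,\ y''\in Y_n^k,\ \|y''\|=r.
\end{equation}
Then pick a unit vector $z_n\in Y_n$ orthogonal to $z_0,\dots,z_{n-1}$.

Let $W$ be the image of $F$ under the isometry that sends the $l$-th basis vector to $z_l$. Let $w\in W^k$ be the image of $v\in F^k$, with $\|w\|\ge r$. Let $n$ be least such that $\tau_n(v)\le r^2$. By \eqref{eq:tail}, we have $\tau_n(v)\ge(1-\theta)r^2$. Write $w=y+y'$, where $y$ collects the coordinates $l<n$ and $y'$ the others. Then $y\in Q_n$ by \eqref{eq:head}, while $y'\in Y_n^k$ and
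\[ (1-\theta)r^2\le\|y'\|^2\le r^2.\]
Since $\|y\|^2=\|w\|^2-\|y'\|^2$, the first conclusion follows. The vector $y''=ry'/\|y'\|$ is at distance at most $r\sqrt\theta\le\eta$ from $y'$. So \eqref{eq:net} gives $\phi(x+w)\ge g(x+y,r)-2\eta$. \qed

\subsection{Proof of Lemma \ref{lem:step}}

If $r_1=0$, take $y=0$. If $r_2=0$, use the definition of $g_Y=g$. Otherwise, let $W$ be given by Lemma \ref{lem:split} for $r=r_2$, and put $\rho=\sqrt{r_1^2+r_2^2}$. Since $g_W=g$, there is $w\in W^k$ with $\|w\|=\rho$ and $\phi(x+w)\le g(x,\rho)+\eta$. The corresponding $y$ satisfies
\[ r_1\le\|y\|\le r_1+\eta\quad\text{and}\quad g(x+y,r_2)\le g(x,\rho)+3\eta.\]
By \eqref{eq:lip}, rescaling $y$ to length $r_1$ costs at most $\eta$ more. As $\eta$ was arbitrary, we are done. \qed

\subsection{Proof of Lemma \ref{lem:tree}}\label{sub:tree}

The tree of balls of $\m K$ may branch at a dense set of levels. We therefore attach a whole curve to each point of a dense subset, and keep every point of that curve available for later branching.

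Let $a_0,a_1,\dots$ be a finite or infinite list of distinct points, dense in $\m K$. Put $p(a,b)=r^2-d(a,b)^2/2$. This function takes values in $[0,r^2]$ and satisfies $p(a,c)\ge\min\{p(a,b),p(b,c)\}$. For $y\in\ell_2$ and $s\in[0,r^2]$, put $G(y,s)=g(x+y,\sqrt{r^2-s})$. By \eqref{eq:lip},
\begin{equation}\label{eq:G}
|G(y,s)-G(y',s')|\le\|y-y'\|+\sqrt{|s-s'|}.
\end{equation}
Fix pairwise orthogonal subspaces $H_0,H_1,\dots$ of $Z^\perp$. We construct maps $\gamma_n:[0,r^2]\to\ell_2$ and finite dimensional subspaces $E_0\subset E_1\subset\cdots$ of $Z$ such that, for all $s,t$:
\begin{itemize}
\item[(a)] $\ip{\gamma_n(s)}{\gamma_l(t)}=\min\{s,t,p(a_n,a_l)\}$ for every $l\le n$,
\item[(b)] $G(\gamma_n(s),s)\le g(x,r)+(1-2^{-n-1})\eta$,
\item[(c)] $\gamma_n(s)\in E_n\oplus H_0\oplus\dots\oplus H_n$.
\end{itemize}

If $n=0$, put $s_0=0$, $\gamma_0(0)=0$ and $E_{-1}=\{0\}$. If $n>0$, choose $j<n$ such that $s_0=p(a_n,a_j)$ is maximal, and let $\gamma_n$ agree with $\gamma_j$ on $[0,s_0]$. In both cases $s_0<r^2$, and
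\[ G(\gamma_n(s),s)\le g(x,r)+(1-2^{-n})\eta\qquad(s\le s_0).\]
Choose $m$ so large that $h=(r^2-s_0)/m$ satisfies $2\sqrt h\le2^{-n-2}\eta$, and put $s_i=s_0+ih$. Applying Lemma \ref{lem:step} $m$ times, we find pairwise orthogonal vectors $y_1,\dots,y_m\in Z\cap E_{n-1}^\perp$, of length $\sqrt h$, such that for every $i\le m$,
\[ G(\gamma_n(s_0)+y_1+\dots+y_i,\,s_i)\le G(\gamma_n(s_0),s_0)+2^{-n-2}\eta.\]
Let $E_n=E_{n-1}\oplus\spn(y_1,\dots,y_m)$. Since $H_n$ is infinite dimensional, there is a linear isometry $J$ from $L_2[s_0,r^2]$ into $\spn(y_1,\dots,y_m)\oplus H_n$ that sends the indicator function of $[s_{i-1},s_i]$ to $y_i$ for each $i$. Set
\[ \gamma_n(s)=\gamma_n(s_0)+J\mathbf 1_{[s_0,s]}\qquad(s_0\le s\le r^2).\]

Condition (c) is clear. For $s\in[s_{i-1},s_i]$ we have $\|\gamma_n(s)-\gamma_n(s_i)\|\le\sqrt h$, so (b) follows from \eqref{eq:G} and the choice of $h$. The range of $J$ is orthogonal to all the earlier curves. This gives (a) for $l=n$, and for $l<n$ it gives
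\[ \ip{\gamma_n(s)}{\gamma_l(t)}=\min\{s,t,s_0,p(a_j,a_l)\}.\]
It remains to see that $\min\{s_0,p(a_j,a_l)\}=p(a_n,a_l)$. The inequality $\le$ is the ultrametric inequality. For the reverse one, $p(a_n,a_l)\le s_0$ by maximality, and therefore $p(a_j,a_l)\ge\min\{s_0,p(a_n,a_l)\}=p(a_n,a_l)$.

Now put $\psi(a_n)=\gamma_n(r^2)$. By (a), $\|\psi(a_n)\|=r$ and $\|\psi(a_n)-\psi(a_l)\|=d(a_n,a_l)$. By (b), $\phi(x+\psi(a_n))\le g(x,r)+\eta$. Extend $\psi$ to $K$ by continuity. \qed

\section{Proof of Theorem \ref{thm:hilbert}}\label{sec:hilbert}

Every embedding of $\ell_2$ into itself is affine, so the copies of $\ell_2$ in $\ell_2$ are the translates of subspaces.

\subsection{The conditions are sufficient}

Let $\m K$ be separable and ultrametric, of diameter at most $r\sqrt2$ with $r>0$. Let $\ell_2=B\cup R$ and $\e>0$, and assume that $\ell_2$ does not embed in $R$. Then $B$ meets every translate of a subspace. We use the notation of Subsection \ref{sub:suff}, with $k=1$.

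Take $W$ from Lemma \ref{lem:split} with $Y=Z$, $x=0$ and $\eta=\e/3$. Fix $w_0\in W$ of norm $r$. The set $w_0+(W\cap w_0^\perp)$ contains a point $w$ of $B$, and $\|w\|\ge r$. Hence there is $y$ with $g(y,r)\le2\e/3$. Lemma \ref{lem:tree}, applied at the point $y$ with $\eta=\e/3$, embeds $\m K$ in $(B)_\e$.

\subsection{The conditions are necessary}

Assume that $\m K$ is unavoidable in $\ell_2$. Then $\m K$ is separable. Fix $\e>0$ and a dense sequence $(v_j)_{j\ge1}$ in $\ell_2$. Let $r_j>0$ be radii, to be chosen below so that the intervals
\[ I_j=[\,r_j-\|v_j\|-4\e,\ r_j+\|v_j\|+4\e\,]\]
are disjoint and increase to infinity. By Lemma \ref{lem:almost}, choose asymptotic sets $A_j\subset\s$ such that $P_j=v_j+r_jA_j$ is $\e$-ultrametric. Let $A=\bigcup_jP_j$, $B=(A)_{3\e}$ and $R=\ell_2\smallsetminus B$.

Given a translate $v+Y$ of a subspace, pick $j$ with $\|v-v_j\|\le\e$ and pick $a\in A_j\cap Y$. The point $v+r_ja$ lies in $(A)_\e$, hence outside $(R)_\e$. So $\ell_2$ does not embed in $(R)_\e$, and there is an embedding $\psi$ of $\m K$ in $(A)_{4\e}=\bigcup_j(P_j)_{4\e}$. Note that the points of $(P_j)_{4\e}$ have their norms in $I_j$.

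Suppose that $\m K$ is unbounded. We use the annulus argument familiar from \cite{DLPS}. Fix $a_0\in K$, and choose radii $r_j$ and points $a_j\in K$ alternately, so that
\[ \max I_j+j<d(a_0,a_j)<\min I_{j+1}-j.\]
For $j>\|\psi(a_0)\|$, the norm of $\psi(a_j)$ falls strictly between $I_j$ and $I_{j+1}$, a contradiction.

So $\m K$ is bounded. Now choose the radii so that the gaps between the $I_j$ exceed the diameter of $\m K$. Then $\psi(K)$ lies in a single $(P_j)_{4\e}$, and $\m K$ is $17\e$-ultrametric. Since $\e$ was arbitrary, $\m K$ is ultrametric. \qed

\section{Proof of Theorem \ref{thm:norm}}\label{sec:norm}

By Theorem \ref{thm:frames}(i), there is an asymptotic set $A\subset\s$ with an overlap $q$ such that $|\ip ab-q(a,b)|\le\e^2$ for all $a,b\in A$. Define
\[ h(x)=\sup_{a\in A}|\ip xa|,\qquad N(x)=\max\{\e\|x\|,h(x)\}.\]
Then $\e\|\cdot\|\le N\le\|\cdot\|$ and $N=1$ on $A$, which gives (i). For (ii) we may assume $n\ge2$. Let $E$ be an $n$-dimensional subspace, and let $c>0$ be such that $h>c$ on $E\cap\s$. It suffices to show that $c^2\le1/n+\e^2$.

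By compactness there is a finite set $\{a_1,\dots,a_M\}\subset A$ such that $\max_i|\ip x{a_i}|>c$ for every $x\in E\cap\s$. For $t\in[0,1]$, the relations $q\ge t$ are nested equivalence relations. We may therefore number the $a_i$ so that all their classes are intervals.

We first find a vector that alternates $n$ times along this list. This is essentially the zigzag lemma of \cite{CFPTT}, and we include a short proof. Let $\chi(s)=\operatorname{sign}(s)\max\{|s|-c,0\}$. The map
\[ x\longmapsto\Big(\sum_{i=1}^M i^{\,j}\,\chi(\ip x{a_i})\Big)_{0\le j\le n-2}\]
from $E\cap\s$ to $\R^{n-1}$ is continuous and odd. By the Borsuk--Ulam theorem it vanishes at some $x$. The sequence $\xi_i=\chi(\ip x{a_i})$ is not zero, and $\sum_i\xi_iP(i)=0$ for every polynomial $P$ of degree at most $n-2$. So its nonzero terms change sign at least $n-1$ times: otherwise, some such $P$ would have $\xi_iP(i)>0$ whenever $\xi_i\ne0$. After replacing $x$ by $-x$ if needed, we obtain a subsequence $b_1,\dots,b_n$ of $(a_i)$ such that $(-1)^j\ip x{b_j}>c$ for all $j$.

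Let $\mathcal P_t$ be the partition of $\{1,\dots,n\}$ given by the relation $q(b_j,b_l)\ge t$. Its classes are intervals, so $|\sum_{j\in C}(-1)^j|\le1$ for each $C\in\mathcal P_t$. Hence
\[ \sum_{j,l=1}^n(-1)^{j+l}q(b_j,b_l)=\int_0^1\sum_{C\in\mathcal P_t}\Big(\sum_{j\in C}(-1)^j\Big)^2dt\le n.\]
Consequently
\[ n^2c^2\le\Big\langle x,\sum_{j=1}^n(-1)^jb_j\Big\rangle^2\le\Big\|\sum_{j=1}^n(-1)^jb_j\Big\|^2\le n+n^2\e^2,\]
and (ii) is proved.

For the converse, let $N\le\|\cdot\|$ be any norm satisfying (i). Choose successively orthonormal vectors $a_1,\dots,a_n$ with $N(a_i)=1$. A functional that norms $a_i$ for $N$ has Euclidean norm at most $1$ and takes the value $1$ at $a_i$, so it equals $\ip\cdot{a_i}$. On the span of the $a_i$ we thus have $N(x)\ge\max_i|\ip x{a_i}|\ge\|x\|/\sqrt n$. \qed

\section{Proof of Theorem \ref{thm:frames}(ii) and of the corollaries}\label{sec:frames}

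\subsection{Construction of the chain}

Let $A\subset\V_k$ be asymptotic. We use the notation of Subsection \ref{sub:suff} with $B=A$. Frames have norm $\sqrt k$, so $g(0,\sqrt k)=0$.

Fix $m\ge1$, and consider the tree of sequences of natural numbers of length at most $m$. Its \emph{leaves} are the sequences of length $m$. Enumerate its nonempty nodes so that each comes after its predecessors. Following this enumeration, Lemma \ref{lem:step} provides maps $y_s\in Z^k$, with pairwise orthogonal ranges and with $\|y_s\|^2=k/m$, such that the sums $x_s=\sum_{i=1}^{|s|}y_{s|i}$ satisfy
\[ g\big(x_s,\sqrt{k(1-|s|/m)}\big)\le|s|/m^2.\]
At each stage, the lemma is applied to the orthogonal complement in $Z$ of the finitely many ranges already chosen. In particular,
\begin{equation}\label{eq:leaf}
\dist(x_s,A)\le1/m\quad\text{for every leaf }s.
\end{equation}

Partition the compact set of positive semidefinite matrices of trace $k/m$ into finitely many cells of diameter at most $1/m^2$. Color a leaf $s$ by the list of the cells containing $y_{s|i}^*y_{s|i}$, for $i=1,\dots,m$. Applying the pigeonhole principle level by level, from the leaves to the root, we find a subtree isomorphic to the whole tree in which all leaves have the same color. We keep only this subtree and relabel it.

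Fix a leaf $\bar s$. Put $\Gamma_m(i/m)=x_{\bar s|i}^*x_{\bar s|i}$ for $0\le i\le m$, and interpolate affinely. If the longest common initial segment of two leaves $s,t$ has length $\lambda$, then $x_s^*x_t=\sum_{i\le\lambda}y_{s|i}^*y_{s|i}$, and so
\begin{equation}\label{eq:gram}
\|x_s^*x_t-\Gamma_m(\lambda/m)\|\le1/m.
\end{equation}
The map $\Gamma_m$ has all the properties of a chain, except that $\Gamma_m(1)$ need not equal $I$. However, $\Gamma_m(1)\to I$ by \eqref{eq:leaf}. The $\Gamma_m$ are $k$-Lipschitz, since the norm of a positive semidefinite matrix is at most its trace. So a subsequence of $(\Gamma_m)$ converges uniformly to a chain $\Gamma$. From now on, $m$ runs through this subsequence.

\subsection{Embedding the $\Gamma$-trees}

Let $T$ be a finite $\Gamma$-tree with overlap $q$. For each $m$ and each $1\le i\le m$, number the classes of the equivalence relation $q\ge i/m$ on $T$. To $u\in T$ associate the leaf whose $i$-th term is the number of the class of $u$, and let $x^m_u$ be the corresponding sum. The leaves associated to $u$ and $v$ have a longest common initial segment of length $\lfloor mq(u,v)\rfloor$. By \eqref{eq:gram},
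\[ (x^m_u)^*x^m_v\longrightarrow\Gamma(q(u,v))=u^*v.\]

Juxtapose the maps $x^m_u$, $u\in T$, into a single map $X_m:\R^{k|T|}\to\ell_2$, and the frames $u\in T$ into a map $X$. We have just shown that $X_m^*X_m\to X^*X$. Write $X_m=V_m(X_m^*X_m)^{1/2}$ and $X=V(X^*X)^{1/2}$, where $V_m$ and $V$ are linear isometries. Choose orthogonal operators $U_m$ with $U_mV=V_m$. Continuity of the square root gives $\|U_mX-X_m\|\to0$. By \eqref{eq:leaf}, the copy $U_mT$ lies in $(A)_\e$ for all large $m$.

If $T$ is only compact, apply this with $\e/2$ to a finite $\e/2$-net of $T$. \qed

\subsection{Proof of Corollary \ref{cor:forbid}}

If every chain makes some $T_i$ a tree, then Theorem \ref{thm:frames}(ii) shows that no $A$ and $\e$ are suitable. Conversely, fix a chain $\Gamma$, and let $A_j$ be an asymptotic $(\Gamma,1/j)$-tree. If no $(A_j)_{1/j}$ is suitable, then some $T_i$ has a copy in infinitely many of these sets. Replacing each member of such a copy by a nearby member of $A_j$, we obtain overlaps $q_j$ on $T_i$ with $\Gamma(q_j(u,v))\to u^*v$ for all $u,v\in T_i$. Any cluster point of $(q_j)$ is an overlap showing that $T_i$ is a $\Gamma$-tree.

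Now let $k\ge2$. Frames with pairwise orthogonal ranges form a $\Gamma$-tree for every $\Gamma$. Conversely, assume that $T$ is a $\Gamma$-tree for every $\Gamma$. Consider the chain $t\mapsto tI$, and the diagonal chain that raises the diagonal entries from $0$ to $1$ one after the other. Their only common values are $0$ and $I$. Since $u^*v=I$ forces $u=v$, distinct members of $T$ satisfy $u^*v=0$. \qed

\subsection{Proof of Corollary \ref{cor:dim}}

Let $\e=1/100$, and let $A$ be an asymptotic $(\Gamma,\e)$-tree for $\Gamma(t)=tI$. Let $B$ be the set of all $u\xi$, where $u\in A$ and $\xi$ is a unit vector of $\R^k$. The first assertion is clear. For $u,v\in A$ and unit vectors $\xi,\zeta$, we have
\[ |\ip{u\xi}{v\zeta}-q(u,v)\ip\xi\zeta|\le\e.\]
The classes of the relation $q\ge9/10$ split $B$ into pieces. For frames in different classes, $\|u\xi-v\zeta\|^2\ge0.18$. So a connected subset of $(B)_\e$ lies in the $\e$-neighborhood of a single piece. For frames in the same class, $\|u\xi-v\xi\|^2\le0.22$. So that neighborhood lies within distance $1/2+\e$ of the range of a single frame $u$. But the unit sphere of a $(k+1)$-dimensional subspace is connected, and contains a vector orthogonal to the range of $u$. \qed

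\section{Proof of Theorem \ref{thm:countable}}\label{sec:countable}

We regard $\s_S$ as a dense subset of $\s$.

Assume (ii), and let $\s_S=B\cup R$ be such that $\s_S$ does not embed in $R$. Then $B$ meets every copy of $\s_S$, which settles the case where $\m Y$ has at most one point. Otherwise $\sqrt2\in S$. Given a finite set $F\subset\s_S$, form the metric space consisting of $F$ and of a copy of $\s_S$ placed at distance $\sqrt2$ from every point of $F$. All its finite subsets embed in $\s_S$. By ultrahomogeneity, it embeds in $\s_S$ by a map fixing $F$. Hence $B$ contains a point orthogonal to $F$. By induction, $B$ contains an infinite orthonormal set, and so a copy of $\m Y$.

Assume now that (ii) fails, so that two distinct points of $\m Y$ have inner product $t\ne0$. We construct a set $B$ that meets every copy of $\s_S$ and contains no two points with inner product $t$.

Choose positive numbers $\delta_0\ge\delta_1\ge\cdots$, with $2\delta_0\le\sqrt{2-2t}$, such that for every great circle $G$ and every $c\in\s$, the set
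\[ \{x\in G:|\ip xc-t|\le2\delta_j\}\]
has normalized arc length at most $2^{-j-2}$. To see that this is possible, note that on $G$ we can write $\ip xc=\rho\cos\alpha$, where $\rho\in[0,1]$ is fixed and $\alpha$ is an angular coordinate. If $2\delta_j<|t|/2$, the set is empty unless $\rho\ge|t|/2$. In that case it confines $\cos\alpha$ to an interval of length at most $8\delta_j/|t|$.

Let $G_0,G_1,\dots$ list the great circles passing through two points of $\s_S$. Since $\sum_j2^{-j-2}<1$, we can choose recursively points $c_n\in G_n$ such that
\[ \forall j<n\quad|\ip{c_n}{c_j}-t|>2\delta_j.\]
Let $B$ be the set of all $x\in\s_S$ such that $\|x-c_n\|<\delta_n$ for some $n$, and let $R=\s_S\smallsetminus B$.

Two points lying in the same one of these balls are at distance less than $\sqrt{2-2t}$. If $x$ lies in the $n$-th ball and $y$ in the $j$-th, with $j<n$, then $|\ip xy-\ip{c_n}{c_j}|<2\delta_j$. In both cases the inner product is different from $t$. So $\m Y$ does not embed in $B$.

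Finally, let $C\subset\s_S$ be a copy of $\s_S$. Its closure is isometric to $\s$, so it is the unit sphere of a subspace. It therefore contains the great circle $G_n$ through two points of $C$, and in particular the point $c_n$. Thus $C$ meets the $n$-th ball, and $C\not\subset R$. So (i) fails. \qed

\end{document}
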